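\documentclass[a4paper,fontsize=11pt,parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,booktabs,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\mathrm{Irr}}

\title{Character degrees in cyclic blocks\\ of arbitrary finite groups}
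\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle

\begin{abstract}\noindent
We prove that the character degrees in every block with a cyclic defect group obey the product formula which governs the cohomology of Deligne--Lusztig varieties. The eigenvalues of Frobenius are replaced by sums of character values over wildly ramified covers of the projective line. Nothing is assumed about the Sylow subgroups, and the classification of finite simple groups is not used. For blocks of defect $1$ we also determine the constant in the formula from the local structure.
\end{abstract}

\section{Introduction}

Let $B$ be a $p$-block of a finite group $G$ with abelian defect group $D$. Broué~\cite{Broue} conjectured that $B$ is isotypic to its Brauer correspondent. Ardito and Sambale~\cite{AS} constructed such isotypies by a method of Usami and Puig in order to verify cases of Brauer's $k(B)$-Conjecture. An isotypy determines $k(B)$ and the Cartan matrix up to basic sets. On the character degrees, however, it imposes only congruences and linear relations.

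For unipotent blocks of finite reductive groups, the geometric form of Broué's Conjecture says much more: the degrees are inversely proportional to the Schur elements of a Hecke algebra which deforms the inertial quotient. For cyclic inertial quotients this goes back to Lusztig's work on Coxeter varieties~\cite{Lusztig} and to Broué--Malle~\cite{BM} (see also \cite[Section~9]{Craven}). The parameters of the Hecke algebra come from eigenvalues of Frobenius, and an arbitrary finite group offers no obvious substitute. We show that a substitute exists whenever $D$ is cyclic.

Suppose that $D\ne1$ is cyclic. Let $\chi_0,\ldots,\chi_e$ be the vertices of the Brauer tree, where $\chi_0$ is the sum of the exceptional characters. Let $d_i$ be the degree of an irreducible constituent of $\chi_i$, and choose signs $\epsilon_i$ which alternate along the tree. Our main result (Theorem~\ref{main}) provides $p$-regular elements $g_1,\ldots,g_l\in G$ such that the numbers $t_i:=\epsilon_i(\chi_i(g_1)+\ldots+\chi_i(g_l))$ are pairwise distinct and
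\begin{equation}\label{formula}
\epsilon_id_i=\frac{c}{\prod_{j\ne i}(t_i-t_j)}\qquad(i=0,\ldots,e)
\end{equation}
for a constant $c$. Up to affine transformations, the degrees allow only finitely many complex solutions $(t_i)$ of \eqref{formula}. The point is that one of them lies in the character fields. This is a non-linear arithmetic condition which is not contained in the theory of Brauer and Dade. If $|D|=p$, we can normalize the $t_i$ as cyclotomic integers with $c=|G:\C_G(D)|\theta(1)$, where $\theta$ is the canonical character (Theorem~\ref{defect1}). For example, the Higman--Sims group has a $5$-block of defect $1$ with degrees $175$, $825$, $1925$, $3200$, $1925$, and the corresponding numbers are $11$, $7$, $3$, $0$, $-1$.

We briefly describe the proof. Products of class sums count Galois covers of the projective line in characteristic $0$. The reduction of such a cover modulo $p$ has wildly ramified tails, whose conductors are bounded by a vanishing cycle inequality. In Section~\ref{secRW} we derive this inequality along the lines of Raynaud~\cite{Raynaud} and Wewers~\cite{Wewers}. Their formula and its extension by Obus~\cite{Obus} are designed for cyclic Sylow subgroups. The main difficulty in our situation is that a tail can involve any $p$-subgroup of $G$. In Sections~\ref{secgen} and~\ref{secwild} we show that the tails of least conductor which are detected by $B$ come from $D$. To this end we add $p^m$ generic branch points weighted by the block idempotent and let $m$ tend to infinity. This device, and the idea of estimating a genus by means of the differentials of the branch points, are taken from the recent preprint \cite{OpenAI} on Alperin's Weight Conjecture. We do not use any result of that preprint. In the last two sections the conductors yield a multiplicative filtration on a subalgebra of the center of $B$, and \eqref{formula} follows by linear algebra.

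We do not obtain new cases of the conjectures of Brauer and Broué, and we do not treat non-cyclic defect groups. The constant $c$ remains undetermined when $|D|>p$.

\section{A method of Raynaud and Wewers}\label{secRW}

We identify $\CC$ with an algebraic closure of $\QQ_p$. Let $\cO$ be its valuation ring with maximal ideal $\fm$. Elements of $\Z(\CC G)$ are regarded as class functions, so products are convolutions. A class function is called \emph{regular} if it vanishes on the $p$-singular elements. In all algebraically closed fields we fix compatible systems of roots of unity, those of $p'$-order being compatible with reduction. Then every tame inertia group has a distinguished generator.

Let $k$ be algebraically closed of characteristic $0$ or $p$, and let $I$ be the absolute Galois group of $k((1/x))$. A \emph{germ} is a continuous homomorphism $\rho\colon I\to G$. Its \emph{wild inertia group} is the image of the wild inertia subgroup of $I$. In terms of the upper ramification groups we put
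\[\sw(\rho):=\int_0^\infty\Bigl(1-\frac{1}{|\rho(I^v)|}\Bigr)\,dv\in\frac{1}{|G|}\ZZ.\]
We call $\rho$ \emph{wild} if $\sw(\rho)>0$.

For a finite set $S\subseteq k$, let $\cH_G(\rho,S)$ be the set of homomorphisms $Y\colon\pi_1(\mathbb{A}^1_k\setminus S)\to G$ which extend $\rho$ and have $p'$-inertia groups at all points of $S$. We identify $Y$ with a possibly disconnected $G$-cover of $\PP^1_k$ together with a \emph{framing}, i.\,e. an isomorphism of its germ at $\infty$ with $\rho$. Framed covers have no automorphisms. The monodromy at $a\in S$ is denoted by $g_a(Y)$. It is $p$-regular and defined up to conjugation in the image of $Y$. Let $\tau_g$ be the germ of the Kummer cover with monodromy $g$ at $0$. In characteristic $0$, the presentation of the fundamental group gives
\begin{equation}\label{frob}
\Bigl(\prod_{a\in S}\alpha_a\Bigr)(g)=\sum_{Y\in\cH_G(\tau_g,S)}\ \prod_{a\in S}\alpha_a(g_a(Y))
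\end{equation}
for regular class functions $\alpha_a$.

In characteristic $p$, the theorem of Katz--Gabber~\cite[Theorem~1.4.1]{Katz} singles out exactly one \emph{special} cover in $\cH_G(\rho,\{0\})$. It has the same image as $\rho$, and for $\rho=\tau_g$ it is the Kummer cover. Being special is preserved by conjugation, by field automorphisms and by scaling $x$.

Now let $K$ be the algebraic closure of a complete discretely valued field, and suppose that the residue field $\kappa$ of $K$ has characteristic $p$. A \emph{disc} $\Delta=\{x:|x-a|\le|\lambda|\}$ with $\lambda\in K^\times$ defines a Gauss valuation on $K(x)$ whose residue field is a rational function field over $\kappa$. The inertia groups of a $G$-cover at this valuation are conjugate $p$-subgroups. The cover is \emph{good} at $\Delta$ if they are trivial, and \emph{bad} otherwise. A good cover has a \emph{reduction}, which is a $G$-cover of $\PP^1_\kappa$. A finite set $S\subseteq\Delta$ is \emph{separated} if it maps injectively onto its image $\overline{S}\subseteq\kappa$.

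\begin{Lem}\label{patch}
Let $S\subseteq\Delta$ be separated. Let $Y$ be any framed $G$-cover of $\PP^1_K$ which is good at $\Delta$, and let $\rho'$ be the germ of its reduction. Consider the framed covers which agree with $Y$ outside $\Delta$, are good at $\Delta$, and are branched in $\Delta$ at most at $S$ with $p'$-inertia groups. Reduction is a bijection from these covers onto $\cH_G(\rho',\overline{S})$ which preserves the monodromy classes. Over the residue class of any $a\in S$ these covers are Kummer covers.

If $g$ is $p$-regular, the covers in $\cH_G(\tau_g,S)$ which are good at $\Delta$ correspond in this way to $\cH_G(\tau_g,\overline{S})$.
\end{Lem}
\begin{proof}
We may assume that $\Delta$ is the unit disc. We work over a sufficiently large complete discrete valuation ring $R\subseteq K$. By field patching~\cite[Theorems~5.9 and~7.1]{HH}, a $G$-cover of the line is the same as a pair of $G$-Galois algebras over the fraction fields of $R\langle x\rangle$ and $R[[1/x]]$, together with an isomorphism over their common overfield. The latter is a complete discretely valued field whose residue field is the Laurent series field in $1/x$. To agree outside $\Delta$ means to have the same second algebra with the same framing.

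By purity, Abhyankar's lemma and Grothendieck's lifting theorem for tame covers (see \cite[Exposés~X and~XIII]{SGA}), the admissible first algebras correspond to the covers of $\mathbb{A}^1_\kappa$ which are tame along $\overline{S}$ and étale elsewhere, and they are Kummer over each residue class. Both algebras are unramified over the overfield. By Hensel's lemma, an isomorphism between them is the same as an isomorphism of the residual germs. The last claim follows from the same theorems applied to $S\cup\{\infty\}\subseteq\PP^1$.
\end{proof}

\begin{Lem}\label{finite}
The set $\cH_G(\rho,S)$ is finite, and it does not change if $k$ is replaced by an algebraically closed extension $k'$.
\end{Lem}
\begin{proof}
This is classical in characteristic $0$. Let $k$ have characteristic $p$, and let $K\subseteq K'$ be algebraic closures of the fraction fields of the Witt rings of $k$ and $k'$. By Garuti's birational lifting theorem~\cite{Garuti}, the special cover with germ $\rho$ is the reduction of a $G$-cover of $\PP^1_K$ which is good at the unit disc. We lift $S$ to $K$. By Lemma~\ref{patch}, every element of $\cH_G(\rho,S)$ over $k'$ is the reduction of a $G$-cover over $K'$ whose branch points lie in a fixed finite subset of $\PP^1(K)$. There are only finitely many such covers, and all of them are defined over $K$. Hence their reductions are defined over $k$. So are the finitely many framings, because $k((1/x))$ is algebraically closed in $k'((1/x))$.
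\end{proof}

For a germ $\rho$ in characteristic $p$ and a class function $\alpha$ we may now define
\[\nu_\rho(\alpha):=\sum_{W\in\cH_G(\rho,\{0\})}\alpha(g_0(W)).\]
This number is invariant under field extensions, under scaling of $x$, and under field automorphisms which fix the roots of unity.

Let $S\subseteq\Delta$ be separated, let $Y\in\cH_G(\rho,S)$ be bad at $\Delta$, and let $a\in S$. Then there is exactly one disc $a\in\Delta_a\subsetneq\Delta$ at which $Y$ is good and has a reduction with wild germ. Indeed, $Y$ is Kummer and hence good at small discs around $a$. In a semistable model (see \cite{Liu}) we therefore find a good component followed by a bad one on the way from $a$ to $\Delta$. An inertia group of the bad component fixes a node on the good one, so the germ there is wild. The uniqueness follows from Lemma~\ref{patch}, since $Y$ is Kummer at all smaller discs around $a$. The reduction at $\Delta_a$ is called the \emph{tail} of $Y$ at $a$, and its germ is denoted by $\rho_a(Y)$.

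By Lemma~\ref{patch}, a tail can be exchanged for any other cover with the same germ (compare the auxiliary covers in \cite{Raynaud}). Hence, for distinct $a_1,\ldots,a_r\in S$ and any function $\omega$ of the monodromy classes at the other points of $S$, we have
\begin{equation}\label{exchange}
\sum_{Y\text{ bad}}\omega(Y)\prod_{j=1}^r\alpha_j(g_{a_j}(Y))=\sum_{\substack{Y\text{ bad with special}\\\text{tails at }a_1,\ldots,a_r}}\omega(Y)\prod_{j=1}^r\nu_{\rho_{a_j}(Y)}(\alpha_j).
\end{equation}

Let $z\in S$, and let $V$ be a connected component of the preimage in $Y$ of the residue class of $z$. We say that $Y$ is \emph{central} at $z$ if the stabilizer $G_V$ centralizes the monodromy at the points of $V$ above $z$. Since $G_V$ contains an inertia group at $\Delta$, the element $g_z(Y)$ then centralizes such a group.

\begin{Prop}\label{vanishing}
Let $S=\{a_1,\ldots,a_r,z_1,\ldots,z_n\}\subseteq\Delta$ be separated, where $r\ge1$ and $n\ge0$. Let $Y\in\cH_G(\rho,S)$ be central at $z_1,\ldots,z_n$, and let $Q$ be an inertia group at $\Delta$.
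\begin{enumerate}[(i)]
\item If $Q\ne1$, then
\[\sum_{j=1}^r\sw(\rho_{a_j}(Y))\le\sw(\rho)+(r-1)\Bigl(1-\frac1{|Q|}\Bigr)-\max\Bigl\{0,\frac1{|\rho(I)|}-\frac1{|Q|}\Bigr\}.\]
In particular, $Y$ is good at $\Delta$ if $r=1$ and $\sw(\rho)=0$.
\item Suppose that $Q\ne1$, that the tails at $a_1,\ldots,a_r$ are special, and that the sum in (i) equals $\sw(\rho)+(r-1)(1-1/|Q|)$. Then $Q$ can be chosen as the Sylow $p$-subgroup of $\rho(I)$, and $Y$ has image in $\N_G(Q)$. Moreover, the $\N_G(Q)$-cover $Y$ satisfies $g_{z_i}(Y)\in\C_G(Q)$ for all $i$, and its tails at $a_1,\ldots,a_r$ have wild inertia group $Q$.
\item If $K$ has characteristic $0$ and $|\rho(I)|=p$, then $Q\ne1$.
\end{enumerate}
\end{Prop}
\begin{proof}
We choose a $G$-equivariant semistable model of $Y$ in which the points above $S\cup\{\infty\}$ specialize to distinct smooth \emph{marked} points. The special fibre of its quotient by $G$ is a tree of lines. After refining the model, we may assume that the nodes are exactly the preimages of the nodes of the tree, that the tree has a component $X_0$ for $\Delta$ which contains no marked point, and that it has a component for every tail.

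For a union $V$ of components, let $\eu(V)$ be the sum of their Euler characteristics after removal of all nodes and marked points. An \emph{end} of $V$ is a marked point or a node joining $V$ to the remaining components. If $V$ is connected with $l$ ends, then $\eu(V)=2-2p_a(V)-l\le2-l$. By the Riemann--Hurwitz formula for the generic fibre, the entire special fibre has
\begin{equation}\label{total}
\eu=-|G|(r+n-1+\sw(\rho)).
\end{equation}
A \emph{branch} is a connected component of the preimage of one of the subtrees attached to $X_0$. We estimate four contributions to \eqref{total}.

\textbf{Part 1:} The components above $X_0$ and the branches without marked points.\\
Such a branch with $l$ ends has $\eu\le2-l\le l$. So the contribution is at most the Euler characteristic of the curve above $X_0$ with only $r+n+1$ fibres removed. A component with stabilizer $G_0$ and inertia group $Q$ maps to $X_0$ by a $G_0/Q$-Galois cover followed by a purely inseparable map. Hence the contribution is at most $-(r+n-1)|G|/|Q|$. In case of equality, each of these branches has one end and the Galois cover is tame. The latter means that $Q$ is the Sylow $p$-subgroup of every point stabilizer on the component.

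\textbf{Part 2:} The branches towards $\infty$.\\
Each of them contains a marked point and meets a component above $X_0$, so it has $\eu\le0$. There are at most $|G|/|Q|$ such branches, and they carry $|G|/|\rho(I)|$ marked points. Thus the contribution is also at most $|G|/|Q|-|G|/|\rho(I)|$. If it is $0$, then each branch has exactly two ends, and these have the same stabilizer.

\textbf{Part 3:} The branches towards $a_j$.\\
These have $\eu\le0$ as before. Let $Q\ne1$. As in Part~1, the components above the disc $\Delta_{a_j}$ contribute at most the Euler characteristic of the tail over $\mathbb{A}^1\setminus\{0\}$, which is $-|G|\sw(\rho_{a_j}(Y))$. Each connected component of the rest has an end on the tail and an end above $X_0$. So it has $\eu\le0$, with equality only if there are no further ends.

\textbf{Part 4:} The branches towards $z_i$.\\
Let $V$ be one of them, and let $g\in\Z(G_V)$ be the monodromy, of order $o$. The $p'$-group $\langle g\rangle$ acts generically freely on $V$ and fixes all $|G_V|/o$ marked points. Therefore
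\[\eu(V)\le o\eu(V/\langle g\rangle)\le o-|G_V|.\]
There are $|G:G_V|$ such branches, and $|G_V|\ge o|Q|$. Hence the contribution is at most $-|G|(1-1/|Q|)$. In case of equality, $G_V=Q'\times\langle g\rangle$ where $Q'$ is the inertia group of every component above $X_0$ which meets $V$.

Adding up and comparing with \eqref{total} gives (i). In the situation of (ii), equality holds in all four parts and Part~2 contributes $0$. The framing distinguishes a marked point with stabilizer $\rho(I)$. Let $Q$ belong to the component which meets the branch through this point. Then $Q$ is the Sylow $p$-subgroup of $\rho(I)$ by Parts~1 and~2. A connected component of a special cover has only one point above $\infty$. So all branches in Parts~1--3 meet the curve above $X_0$ exactly once. Together with Part~4, this shows that the inertia group is $Q$ for all components above $X_0$ in the distinguished connected component of the special fibre. The stabilizer of that connected component is the image of $Y$, which therefore normalizes $Q$. The remaining assertions of (ii) follow from Parts~3 and~4.

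Finally, suppose that $Q=1$ and $\sw(\rho)=0$. Then again equality holds everywhere, and $\rho(I)$ is a $p'$-group by Parts~1 and~2. This proves (iii).
\end{proof}

\section{Generic branch points}\label{secgen}

In this section we show that non-central covers can be neglected $p$-adically. The following estimate is a logarithmic variant of an idea from \cite{OpenAI}. All degrees of divisors are taken over $F$.

\begin{Lem}\label{genus}
Let $k$ be algebraically closed of characteristic $p$, let $w_1,\ldots,w_n$ be indeterminates with $n\ge2$, and let $F/k(w_1,\ldots,w_n)$ be a finite extension of inseparable degree at most $p^h$. Let $E$ be a regular integral curve with a finite map of degree $d$ onto $X:=\PP^1_F$. Let $S_E$ be the reduced preimage of $\{w_1,\ldots,w_n\}$. Then the dualizing sheaf satisfies
\[\deg\omega_{E/F}+\deg S_E\ge d\bigl(n-2-(h+1)\log_pd\bigr).\]
\end{Lem}
\begin{proof}
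The sheaf $\Omega_{E/k}(\log S_E)$ of absolute logarithmic differentials is locally free of rank $n+1$. The conormal sequence of a projective embedding over $F$ gives $\det\Omega_{E/k}\cong\omega_{E/F}$. So the left hand side is the degree of $\Omega_{E/k}(\log S_E)$.

The bundle $\cE:=\Omega_{X/k}(\log S_X)$ is an extension of a line bundle of degree $n-2$ by a trivial bundle. Hence it is a sum of line bundles of non-negative degree. A global section of its dual consists of a derivation $\partial$ of $F/k$ and a vector field $\xi$ on $X/F$ such that $\partial w_i=\xi(w_i)$ for all $i$. These pairs form a space of dimension at most $h+3$. Thus at least $n-h-2$ summands of $\cE$ have positive degree, and every summand has degree at most $h+1$.

For large $s$, the fields $k(X)k(E)^{p^{s-j}}$ define a tower $E=E_s\to\ldots\to E_0\to X$ of regular curves in which $E_0\to X$ is separable. Let $\cE_j$ be the pullback of $\Omega_{E_j/k}(\log S_{E_j})$ to $E$, and pull back $\cE$ as well. Since $\cE\to\cE_0$ is injective, $\deg\cE_0\ge d(n-2)$.

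Let $\mathcal{K}_j$, $\mathcal{I}_j$ and $\mathcal{Q}_j$ be the kernel, image and cokernel of $\cE_{j-1}\to\cE_j$. We have $k(E_{j-1})=k(X)k(E_j)^p$. At a closed point of $E_j$ we choose a uniformizer and lift a $p$-basis of the residue field adapted to the residue extension. In this way we obtain a $p$-basis $y_0,\ldots,y_n$ of the local ring such that $y_0^p,\ldots,y_{l-1}^p,y_l,\ldots,y_n$ is a $p$-basis of the local ring of $E_{j-1}$ for some $l$, and both contain a uniformizer. It follows that the three sheaves are locally free, and that $dy\mapsto d(y^p)$ identifies the Frobenius pullback of $\mathcal{Q}_j$ with $\mathcal{K}_j$. Hence $\deg\mathcal{K}_j=p\deg\mathcal{Q}_j$ and
\[\deg\cE_j=\frac1p\deg\cE_{j-1}+\Bigl(1-\frac1p\Bigr)\deg\mathcal{I}_j.\]
At the generic point we have $\Omega_{E_j/X}=\Omega_{E_j/E_{j-1}}$. So $\cE\to\mathcal{I}_j$ is generically surjective, and its kernel has rank at most $\log_pd$. This kernel has degree at most $d(h+1)\log_pd$. Thus $\deg\mathcal{I}_j$ satisfies the claimed bound, and by induction so does $\deg\cE_j$.
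\end{proof}

We fix the following setup. Let $k$ be algebraically closed of characteristic $p$. Either $K_0=k((\pi))$ and $\rho$ is a germ over $k$, or $K_0$ is the fraction field of the Witt ring of $k$ with the $p$-th roots of unity adjoined and $\rho=\tau_g$, where $g$ is $p$-regular or of order $p$. Let $\lambda\in K_0^\times$ and $\Delta:=\{|x|\le|\lambda|\}$, and let $\{a_1,\ldots,a_r\}\subseteq K_0\cap\Delta$ be separated. For $n=p^m$, let $M$ be the completion of $K_0(w_1,\ldots,w_n)$ at the Gauss valuation, and let $K$ be its algebraic closure. We put
\[z_i:=\lambda w_i,\qquad S:=\{a_1,\ldots,a_r,z_1,\ldots,z_n\}.\]
Let $M_0\subseteq M$ be the fixed field of the cyclic permutation of the $w_i$, and let $\Gamma$ be a Sylow pro-$p$-subgroup of $\operatorname{Aut}(K/M_0)$. Then $\Gamma$ preserves the valuation, permutes the $z_i$ transitively, and acts on the finite set $\cH_G(\rho,S)$ compatibly with the monodromy classes.

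\begin{Prop}\label{central}
Let $h\ge0$. If $m$ is sufficiently large, then every $Y\in\cH_G(\rho,S)$ whose $\Gamma$-orbit has length at most $p^h$ is central at $z_1,\ldots,z_n$.
\end{Prop}
\begin{proof}
The stabilizer of $Y$ in $\operatorname{Aut}(K/M)$ has an index whose $p$-part is at most $p^h$. Since $Y$ has no automorphisms, it descends with its framing to a finite separable extension $L/M$ with $|L:M|_p\le p^h$. The curve $Y_L$ is smooth, because its germ is defined over $K_0$ or $k$ as above and all other ramification is tame.

By Epp's theorem~\cite{Epp}, there is a finite normal extension $K_1/K_0$ such that a uniformizer of $K_1$ is a uniformizer for all extensions of the Gauss valuation of $\Delta$ to $Y_{LK_1}$. The degree $|LK_1:MK_1|$ divides $|L:M|$, and $MK_1$ has residue field $k(w_1,\ldots,w_n)$. We replace $L$ by $LK_1$. Then the residue field $F$ of $L$ satisfies the hypothesis of Lemma~\ref{genus}. Let $\mathcal{Y}$ be the normalization in $Y_L$ of the projective line with coordinate $x/\lambda$ over the valuation ring of $L$. It is finite and flat over this line, and its special fibre $Y_0$ is reduced.

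Let $E$ run through the components of the normalization of $Y_0$. Their degrees sum to $|G|$. Let $\delta$ be the $F$-dimension of $(\bigoplus_E\cO_E)/\cO_{Y_0}$, and let $\delta_i$ be the part supported above $w_i$. Let $y_i$, $y_i'$ and $y_i''$ be the degrees of the reduced fibres of $Y_L$ above $z_i$, of $Y_0$ above $w_i$, and of $\coprod E$ above $w_i$. The closure in $\mathcal{Y}$ of the first fibre contains the second, so $y_i'\le y_i$. Moreover, $y_i''\le y_i'+\delta_i$. By flatness $\deg\omega_{Y_L}=\sum_E\deg\omega_{E/F}+2\delta$. The Riemann--Hurwitz formula and Lemma~\ref{genus} now give
\begin{align*}
\sum_{i=1}^n(y_i-y_i')&\le\Bigl(\deg\omega_{Y_L}+\sum_iy_i\Bigr)-\Bigl(\sum_E\deg\omega_{E/F}+\sum_iy_i''\Bigr)\\
&\le|G|\bigl(r+1+\sw(\rho)+(h+1)\log_p|G|\bigr).
\end{align*}

Suppose that $y_i=y_i'$. Then distinct closed points of $Y_L$ above $z_i$ have distinct specializations. A connected component $V$ above the residue class of $z_i$ specializes to a single closed point of $Y_0$. Hence $G_V$ fixes the corresponding closed point of $Y_L$. Since $L$ contains the $p'$-roots of unity, the decomposition group of this point centralizes its inertia group. So $Y$ is central at $z_i$.

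Consequently, the number of non-central points is bounded independently of $m$. These points are permuted by the stabilizer of $Y$ in $\Gamma$, whose orbits on the $z_i$ have length at least $p^{m-h}$. For large $m$ there can be none.
\end{proof}

For quantities depending on $m$ we write $\approx$ if their difference tends to $0$ in the $p$-adic sense. For a class function $\varepsilon$ with values in $\cO$ we put
\[\varepsilon[Y]:=\prod_{i=1}^n\varepsilon(g_{z_i}(Y)).\]
We will consider sums $\sum_Y\omega(Y)\varepsilon[Y]$ over $\Gamma$-stable sets, where $\omega$ is $\Gamma$-invariant and $p$-adically bounded independently of $m$. Up to a fixed denominator, the orbits of length greater than $p^h$ contribute multiples of $p^h$. So up to $\approx$ we have the following rules:
\begin{enumerate}[(R1)]
\item Only the covers in \emph{short} orbits (of length at most $p^h$, for fixed $h$ and large $m$) matter. These covers are central at all $z_i$.
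\item Covers with $\varepsilon(g_{z_i}(Y))\in\fm$ for all $i$ may be omitted.
\item We may replace $\varepsilon$ by a class function which is congruent to $\varepsilon$ modulo $\fm$ on all $g_{z_i}(Y)$.
\end{enumerate}
Rule (R3) holds because on a short orbit each class occurs among the $g_{z_i}(Y)$ with multiplicity divisible by $p^{m-h}$. Recall that block idempotents are regular and have values in $\cO$.

\begin{Lem}\label{tame}
Let $\varepsilon$ be a block idempotent, $\alpha$ a regular class function and $g$ a $p$-regular element of $G$. Then
\[\sum_{W\in\cH_G(\tau_g,\{0,w_1,\ldots,w_n\})}\alpha(g_0(W))\prod_{i=1}^n\varepsilon(g_{w_i}(W))\approx(\alpha\varepsilon)(g),\]
where the covers $W$ are taken over the algebraic closure of $k(w_1,\ldots,w_n)$.
\end{Lem}
\begin{proof}
We use the setup in characteristic $0$ with $r=1$, $a_1=0$ and $\lambda=1$. By \eqref{frob}, the corresponding sum over $\cH_G(\tau_g,S)$ equals $(\alpha\varepsilon^n)(g)=(\alpha\varepsilon)(g)$. By (R1) and Proposition~\ref{vanishing}(i), we may restrict it to the good covers. Now Lemma~\ref{patch} applies.
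\end{proof}

\section{Wild covers and blocks}\label{secwild}

From now on, $B$ is a block of $G$ with idempotent $1_B$, cyclic defect group $D\ne1$ and inertial index $e$. Let $U=\langle u\rangle$ be the subgroup of order $p$ in $D$, and let $C:=\C_G(U)$ and $N:=\N_G(U)$. We recall some facts from Dade's theory (see \cite{Dade} or \cite[Chapter~VII]{Feit}).

The blocks of $C$ which induce to $B$ are conjugate in $N$, and each has a unique irreducible Brauer character. Let $\theta$ be one of these characters. Its stabilizer $T$ in $N$ satisfies $|T:C|=e$. The idempotents of these blocks sum to the idempotent $1_b$ of a block $b$ of $N$ with defect group $D$ and inertial index $e$. We have $1_B\equiv1_b\pmod\fm$ on $C$. If a $p$-subgroup $P$ is not conjugate to a subgroup of $D$, then $1_B\equiv0\pmod\fm$ on $\C_G(P)$.

For a coset $sC$ in $N$, let $\mathcal{V}(sC)$ be the space of regular elements of $\Z(\CC N)1_b$ which are supported on $sC$. The irreducible Brauer characters of $b$ are induced from the extensions of $\theta$ to $T\trianglelefteq N$. They vanish outside $T$ and are proportional on each coset of $C$. Hence
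\begin{equation}\label{dimV}
\dim\mathcal{V}(sC)\le1,\qquad\text{and}\qquad\mathcal{V}(sC)=0\text{ unless }s\in T.
\end{equation}

Next we describe the germs with wild inertia group $U$. Such a germ has the form $\zeta\tau_s$, where $s\in N$ is $p$-regular and $\zeta\colon I\to U$ is a cocycle for the action through $\tau_s$. By Artin--Schreier theory,
\[\mathrm{H}^1(I,U)\cong x^{\sigma(s)}k((1/x))\big/\bigl\{y^p-y:y\in x^{\sigma(s)}k((1/x))\bigr\},\]
where $0\le\sigma(s)<1$ and $s\mapsto\sigma(s)$ induces an embedding $N/C\to\frac1{p-1}\ZZ/\ZZ$. The upper ramification jump is the least degree of a representative of $\zeta$. For $s\notin C$, we fix a cocycle $\zeta$ belonging to $x^{\sigma(s)}$ and depending only on $sC$, and we define $\rho_s:=\zeta\tau_s$. It is convenient to put
\[\sigma(\rho):=\frac{p}{p-1}\sw(\rho)\]
for every germ $\rho$, so that $\sigma(\rho_s)=\sigma(s)$.

\begin{Lem}\label{small}
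Let $\rho$ be a germ with $0<\sigma(\rho)<1$ whose wild inertia group lies in $D$. Then, after scaling $x$, the germ $\rho$ is conjugate to some $\rho_s$.
\end{Lem}
\begin{proof}
By definition, $\sigma(\rho)$ is at least the last upper jump. The first jump is that of a quotient with wild inertia group of order $p$, so it is at least $1/(p-1)$. In a cyclic extension the second jump is at least $p$ times the first (see \cite{Schmid}). Hence the wild inertia group is $U$. Since the jump is less than $1$, the cocycle belongs to a non-zero multiple of $x^{\sigma(s)}$ with $\sigma(s)>0$.
\end{proof}

The equation $y^p-y=x^{\sigma(s)}$ extends $\zeta$ to a cocycle on $\pi_1(\mathbb{A}^1\setminus\{0\})$ which splits on the inertia groups at $0$. Let $0\in S$, and let $Y\in\cH_N(\rho_s,S)$ have monodromy in $C$ at all points of $S\setminus\{0\}$. Then $Y$ is a Kummer cover modulo $C$. Therefore \emph{twisting}, i.\,e. the map $Y\mapsto Y':=\zeta^{-1}Y$, is a bijection from these covers onto the covers in $\cH_N(\tau_s,S)$ with the same property. It preserves all monodromy classes. In particular, $\cH_N(\rho_s,\{0\})$ consists of the special cover alone, and its monodromy at $0$ is $s$.

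For a regular class function $\alpha$ of $G$ and a coset $s_0C\ne C$ we define $f_\alpha=f_{\alpha,s_0C}$ on $N$ by
\[f_\alpha(s):=\begin{cases}\nu_{\rho_s}(\alpha)&\text{if }s\in s_0C\text{ is $p$-regular},\\0&\text{otherwise}.\end{cases}\]
This is a class function, since conjugation in $N$ only multiplies $\zeta$ by a scalar, which can be absorbed by scaling $x$. The next proposition is the step which removes all assumptions on the Sylow subgroups.

\begin{Prop}\label{key}
Let $\alpha\in\Z(\CC G)1_B$ be regular, and let $\rho$ be a wild germ. Suppose that $\nu_{\rho'}(\alpha)=0$ for all germs $\rho'$ with $0<\sigma(\rho')<\sigma(\rho)$ over all algebraically closed fields of characteristic $p$.
\begin{enumerate}[(i)]
\item If the wild inertia group of $\rho$ is not conjugate to a subgroup of $D$, then $\nu_\rho(\alpha)=0$.
\item If $\rho=\rho_{s_0}$, then $f_{\alpha,s_0C}\in\mathcal{V}(s_0C)$.
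\end{enumerate}
\end{Prop}
\begin{proof}
We use the setup of Section~\ref{secgen} with $K_0=k((\pi))$, $r=1$, $a_1=0$ and $\lambda\in\{\pi,\pi^{-1}\}$. In both cases the $z_i$ are algebraically independent over $k$. By Lemma~\ref{finite}, the sum
\[\sum_{Y\in\cH_G(\rho,S)}\alpha(g_0(Y))1_B[Y]=\Sigma_{\mathrm{good}}(\lambda)+\Sigma_{\mathrm{bad}}(\lambda)\]
does not depend on $\lambda$. Here we have split it according to whether $Y$ is good or bad at $\Delta$.

Let $Y$ be good at $\Delta$. By Lemma~\ref{patch} we can replace its reduction by the special cover with the same germ. This gives a cover $W\in\cH_G(\rho,\{0\})$ which is good at $\Delta$. By Lemma~\ref{finite}, $W$ is defined over $k$. So $W$ is good at the unit disc, and its reduction there has the wild germ $\rho$. Hence $W$ is bad at the larger discs around $0$, while at the smaller ones its reduction is the Kummer cover with monodromy $g_0(W)$. It follows that $\Sigma_{\mathrm{good}}(\pi^{-1})=0$. For $\lambda=\pi$, the covers $Y$ which lead to a given $W$ correspond to $\cH_G(\tau_{g_0(W)},\overline{S})$. Lemma~\ref{tame} yields $\Sigma_{\mathrm{good}}(\pi)\approx\nu_\rho(\alpha1_B)=\nu_\rho(\alpha)$. Altogether,
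\begin{equation}\label{twoends}
\nu_\rho(\alpha)\approx\Sigma_{\mathrm{bad}}(\pi^{-1})-\Sigma_{\mathrm{bad}}(\pi).
\end{equation}
By \eqref{exchange} we have
\[\Sigma_{\mathrm{bad}}(\lambda)=\sum_{Y\text{ bad with special tail at }0}\nu_{\rho_0(Y)}(\alpha)1_B[Y].\]
Let $Y$ lie in a short orbit and give a non-zero term. By hypothesis, $\sw(\rho_0(Y))\ge\sw(\rho)$. So equality holds in Proposition~\ref{vanishing}(i). If $P$ is the wild inertia group of $\rho$, then Proposition~\ref{vanishing}(ii) shows that $Y$ has image in $\N_G(P)$ and that $g_{z_i}(Y)\in\C_G(P)$ for all $i$. In the situation of (i), rule (R2) gives $\Sigma_{\mathrm{bad}}(\lambda)\approx0$, and the claim follows from \eqref{twoends}.

For (ii) let $\rho=\rho_s$ for any $p$-regular $s\in s_0C$, so that $P=U$. Let $\mathcal{T}$ be the set of $Y\in\cH_N(\rho_s,S)$ with $g_{z_i}(Y)\in C$ for all $i$ whose twist $Y'$ is good at $\Delta$. Twisting commutes with $\Gamma$, and a cover in a short orbit of $\cH_N(\tau_s,S)$ is good by Propositions~\ref{central} and~\ref{vanishing}(i). Thus we may restrict $\Sigma_{\mathrm{bad}}(\lambda)$ to $\mathcal{T}$.

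If $\lambda=\pi$, then the Artin--Schreier equation splits over $\Delta$. So every $Y\in\mathcal{T}$ is good at $\Delta$, and $\Sigma_{\mathrm{bad}}(\pi)\approx0$. Now let $\lambda=\pi^{-1}$ and $Y\in\mathcal{T}$. Over the residue class of $0$ in $\Delta$, which contains the unit disc, $Y'$ is the Kummer cover with monodromy $s':=g_0(Y')\in s_0C$. Hence the reduction of $Y$ at the unit disc is the special cover with germ $\rho_{s'}$. So $Y$ is bad at $\Delta$, has a special tail, and contributes $f_\alpha(s')1_B[Y]$. By (R3) we may replace $1_B$ by $1_b$, which vanishes outside $C$. Lemmas~\ref{patch} and~\ref{tame}, applied to $N$, give
\[\Sigma_{\mathrm{bad}}(\pi^{-1})\approx\sum_{Y'\in\cH_N(\tau_s,S)\text{ good}}f_\alpha(g_0(Y'))1_b[Y']\approx(f_\alpha1_b)(s).\]
By \eqref{twoends}, $f_\alpha$ and $f_\alpha1_b$ agree on the $p$-regular elements of $s_0C$. Both are supported on $s_0C$, and $f_\alpha1_b$ is regular by block orthogonality. Hence $f_\alpha=f_\alpha1_b$.
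\end{proof}

\section{Cyclic defect groups}

Let $\chi_1,\ldots,\chi_e$ be the non-exceptional characters of $B$, and let $\chi_0$ be the sum of the remaining irreducible characters of $B$. Let $d_i$ and $\epsilon_i$ be as in the introduction. The projective indecomposable characters are the sums of adjacent vertices. So the functions $\epsilon_i\chi_i$ agree on the $p$-singular elements, and $\sum_i\epsilon_id_i=0$. By \cite[Theorem~1]{Dade} we may choose the signs such that $\epsilon_i\chi_i(u)=|N:T|\theta(1)$.

Let $A\cong\CC^{e+1}$ be the algebra of those $\alpha\in\Z(\CC G)1_B$ which act by a single scalar $\alpha_i$ on the constituents of each $\chi_i$. Thus $\alpha(g)=\frac1{|G|}\sum_i\alpha_id_i\chi_i(g^{-1})$. We define
\[\tr(\alpha):=\frac1{|G|}\sum_{i=0}^e\epsilon_id_i\alpha_i.\]
The bilinear form $\tr(\alpha\beta)$ on $A$ is non-degenerate. The regular elements of $\Z(\CC G)1_B$ form the hyperplane $A^0:=\ker(\tr)$ of $A$, and
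\begin{equation}\label{trace}
\alpha(u)=|N:T|\theta(1)\tr(\alpha)\qquad(\alpha\in A).
\end{equation}
For $0\le i<e$ let
\[A_i:=\bigl\{\alpha\in A^0:\nu_\rho(\alpha)=0\text{ for all germs }\rho\text{ with }0<\sigma(\rho)<1-i/e\bigr\}.\]
For $i\ge1$ and $\alpha\in A_i$, the \emph{leading term} of $\alpha$ is $f_{\alpha,sC}$, where $\sigma(s)=1-i/e$. It lies in $\mathcal{V}(sC)$ by Proposition~\ref{key}.

\begin{Lem}\label{filtration}
We have $A_0=\CC1_B$, $A_{e-1}=A^0$, $\dim A_i=i+1$ and $A_i^\perp=A_{e-1-i}$. Moreover, $A_iA_j\subseteq A_{i+j}$ whenever $i+j<e$. For $i\ge1$ the leading term induces an isomorphism from $A_i/A_{i-1}$ onto the corresponding space $\mathcal{V}(sC)$.
\end{Lem}
\begin{proof}
Let $\alpha\in A^0$, and let $\rho$ be a wild germ with $\nu_\rho(\alpha)\ne0$ such that $\sigma(\rho)$ is minimal. Suppose that $\sigma(\rho)<1$. By Proposition~\ref{key}(i) and Lemma~\ref{small}, we may assume that $\rho=\rho_s$. Proposition~\ref{key}(ii) and \eqref{dimV} give $s\in T$, that is, $e\sigma(\rho)\in\ZZ$. It follows that $A_{e-1}=A^0$ and that the leading term on $A_i$ has kernel $A_{i-1}$. Hence $\dim A_i/A_{i-1}\le1$ and $\dim A_i\ge i+1$.

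Let $r\in\{2,3\}$ and $\alpha^{(j)}\in A_{i_j}$ with $i_1+\ldots+i_r<e$. We choose a separated set $S=\{a_1,\ldots,a_r\}$ in characteristic $0$. All covers in $\cH_G(\tau_u,S)$ are bad by Proposition~\ref{vanishing}(iii). So \eqref{frob} and \eqref{exchange} give
\[(\alpha^{(1)}\cdots\alpha^{(r)})(u)=\sum_{Y\text{ with special tails}}\ \prod_{j=1}^r\nu_{\rho_{a_j}(Y)}(\alpha^{(j)}).\]
A non-zero term requires
\[\sum_j\sigma(\rho_{a_j}(Y))\ge r-1+\frac1e\ge r-1+\frac1{p-1}.\]
On the other hand, Proposition~\ref{vanishing}(i) with $n=0$ yields
\[\sum_j\sigma(\rho_{a_j}(Y))\le\frac p{p-1}\Bigl(r-1-\frac1p-\frac{r-2}{|Q|}\Bigr).\]
The right hand side is $1$ for $r=2$, and it is less than $2+\frac1{p-1}$ for $r=3$. So all terms vanish, and $\tr(\alpha^{(1)}\cdots\alpha^{(r)})=0$ by \eqref{trace}.

The case $r=2$ shows that $A_i$ is orthogonal to $A_{e-1-i}$. Since $\dim A=e+1$, we obtain $\dim A_i=i+1$ and $A_i^\perp=A_{e-1-i}$. In particular, $A_0=(A^0)^\perp=\CC1_B$. The case $r=3$ gives $A_iA_j\subseteq A_{e-1-i-j}^\perp=A_{i+j}$.
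\end{proof}

This brings us to the first main theorem.

\begin{Thm}\label{main}
Let $B$ be a block of a finite group $G$ with non-trivial cyclic defect group. Then there exist $p$-regular elements $g_1,\ldots,g_l\in G$ such that the numbers
\[t_i:=\epsilon_i\bigl(\chi_i(g_1)+\ldots+\chi_i(g_l)\bigr)\qquad(i=0,\ldots,e)\]
are pairwise distinct and $\epsilon_id_i\prod_{j\ne i}(t_i-t_j)$ does not depend on $i$.
\end{Thm}
\begin{proof}
For $e=1$ we take the identity element. Let $e>1$. By Lemma~\ref{filtration}, there exists $s$ with $\sigma(s)=1/e$ such that $\nu_{\rho_s}$ vanishes on $A_{e-2}$, but not on $A^0$. Let $g_1,\ldots,g_l$ be the elements $g_0(W)^{-1}$ where $W$ runs through $\cH_G(\rho_s,\{0\})$. Let $t\in A$ have the coordinates $t_i$ given in the statement. Then $\nu_{\rho_s}(\alpha)=\tr(t\alpha)$ for all $\alpha\in A$. Hence $t\in A_{e-2}^\perp=A_1$ and $t\notin\CC1_B$. By Lemma~\ref{filtration}, $t^j\in A_j\subseteq A^0$ for $j<e$. This means that
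\begin{equation}\label{powers}
\tr(t^j)=0\qquad(j=0,\ldots,e-1).
\end{equation}

Suppose that the $t_i$ are not pairwise distinct. Since they are not all equal, we can choose a value $v\ne t_0$ among them. Let $J:=\{i:t_i=v\}$. The idempotent of $A$ corresponding to $J$ is a polynomial of degree less than $e$ in $t$. So $\sum_{i\in J}\epsilon_id_i=0$ by \eqref{powers}. This is impossible, as is known from Harada~\cite{Harada}. Indeed, for $i\ge1$ the class sum of $u$ acts on $\chi_i$ by
\[\frac{|G:C||N:T|\theta(1)}{\epsilon_id_i}.\]
These numbers are congruent modulo $p$. They are prime to $p$, since $\theta(1)_p=|C:D|_p$ and $(d_i)_p=|G:D|_p$. Hence $\sum_{i\in J}\epsilon_id_i/(\epsilon_1d_1)\equiv|J|\not\equiv0\pmod p$, because $1\le|J|\le e<p$.

Finally, \eqref{powers} implies
\[\epsilon_id_i\prod_{j\ne i}(t_i-t_j)=|G|\tr\Bigl(\prod_{j\ne i}(t-t_j1_B)\Bigr)=|G|\tr(t^e).\qedhere\]
\end{proof}

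The last two paragraphs of the proof apply to every $t\in A_1\setminus A_0$. These elements differ only by affine transformations of their coordinates.

\begin{Cor}\label{belyi}
In the situation of Theorem~\ref{main}, the rational function $\prod_i(x-t_i)^{\epsilon_id_i}$ is unramified outside the fibres over $0$, $1$ and $\infty$. If $e$ is odd and $\chi_0,\ldots,\chi_e$ are rational-valued, then $d_0d_1\cdots d_e$ is a square.
\end{Cor}
\begin{proof}
By \eqref{formula}, the logarithmic derivative is $c/\prod_i(x-t_i)$, and the value of the function at $\infty$ is $1$. For the second claim we multiply the $e+1$ equations \eqref{formula} and note that $c$ and the $t_i$ are rational.
\end{proof}

\section{Blocks of defect 1}

In this section let $D=U$. Then $\theta$ is the restriction of the canonical character of $C$ to the $p$-regular elements. The first non-vanishing traces can now be computed in $N$.

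\begin{Lem}\label{top}
Let $1\le i_1,\ldots,i_r<e$ with $i_1+\ldots+i_r=e$. Let $\alpha^{(j)}\in A_{i_j}$ have leading term $\beta^{(j)}\in\Z(\CC N)$. Then
\[(\alpha^{(1)}\cdots\alpha^{(r)})(u)=(\beta^{(1)}\cdots\beta^{(r)})(u).\]
\end{Lem}
\begin{proof}
We use the setup of Section~\ref{secgen} in characteristic $0$ with $\rho=\tau_u$ and $\lambda=1$. By \eqref{frob}, (R1), Proposition~\ref{vanishing}(iii) and \eqref{exchange},
\[(\alpha^{(1)}\cdots\alpha^{(r)})(u)\approx\sum_{\substack{Y\text{ bad with special}\\\text{tails at }a_1,\ldots,a_r}}1_B[Y]\prod_{j=1}^r\nu_{\rho_{a_j}(Y)}(\alpha^{(j)}).\]
Let $Y$ lie in a short orbit. Each $g_{z_i}(Y)$ centralizes a conjugate of the inertia group $Q$. By (R2) we may assume that $|Q|=p$. If $Y$ gives a non-zero term, then $\sigma(\rho_{a_j}(Y))\ge1-i_j/e$ for all $j$. These lower bounds sum to $r-1$. So all of them are attained, and Proposition~\ref{vanishing}(ii) applies.

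Let $\mathcal{T}$ be the set of bad covers $Y\in\cH_N(\tau_u,S)$ such that $g_{z_i}(Y)\in C$ for all $i$, and such that for all $j$ the tail at $a_j$ is special with wild inertia group $U$ and $\sigma(\rho_{a_j}(Y))=1-i_j/e$. We have shown that the sum may be restricted to $\mathcal{T}$. For $Y\in\mathcal{T}$, the germ at $a_j$ is $\rho_s$ with $s=g_{a_j}(Y)$, up to scaling. With (R3) we obtain
\begin{equation}\label{local}
(\alpha^{(1)}\cdots\alpha^{(r)})(u)\approx\sum_{Y\in\mathcal{T}}1_b[Y]\prod_{j=1}^r\beta^{(j)}(g_{a_j}(Y)).
\end{equation}

Now we replace $(G,B)$ by $(N,b)$. In $N$ we have $\nu_{\rho_s}(\beta^{(j)})=\beta^{(j)}(s)$ for all $p$-regular $s\in N\setminus C$. By the first paragraph of the proof of Lemma~\ref{filtration}, $\beta^{(j)}$ lies in the space $A_{i_j}$ of $b$ and is its own leading term. So \eqref{local} also holds with $(\beta^{(1)}\cdots\beta^{(r)})(u)$ on the left hand side.
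\end{proof}

\begin{Thm}\label{defect1}
Let $B$ be a block of a finite group $G$ with defect group $D$ of order $p$ and canonical character $\theta$. Then there exist cyclotomic integers $t_0,\ldots,t_e$ such that
\[\epsilon_id_i=\frac{|G:\C_G(D)|\theta(1)}{\prod_{j\ne i}(t_i-t_j)}\qquad(i=0,\ldots,e).\]
They arise from the numbers in Theorem~\ref{main} by an affine transformation.
\end{Thm}
\begin{proof}
For $e=1$ we take $t_0=0$, and for $t_1$ the scalar by which the class sum of $u$ acts on $\chi_1$, divided by $|N:T|$. This is an integer by Frobenius reciprocity and the argument of Step~2 below, which we carry out for this case at the end. Now let $e>1$.

Let $\widehat\theta$ be an extension of the canonical character to $T$, and let $\psi:=\widehat\theta^N\in\Irr(b)$. These characters are inflated from characters of defect $0$ of $T/U$ and $N/U$. In particular, they vanish on the $p$-singular elements outside $C$. Let $s_0\in T$ with $\sigma(s_0)=1/e$.

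\textbf{Step 1:} The constant.\\
Define $\beta(y):=e\psi(1)\psi(y^{-1})/|N|$ for $y\in s_0^{-1}C$ and $\beta(y):=0$ otherwise. Then
\[\beta=\sum_{\mu\in\Irr(T/C)}\mu(s_0^{-1})\,1_\mu,\]
where $1_\mu$ is the central idempotent of $(\mu\widehat\theta)^N$. So $\beta\in\mathcal{V}(s_0^{-1}C)$ and $\beta^e(u)=e\psi(1)^2/|N|$. By Lemma~\ref{filtration}, there exists $t\in A_1\setminus A_0$ with leading term $\beta$. Since $\psi(1)=|N:T|\theta(1)$, Lemma~\ref{top} and \eqref{trace} give
\[|G|\tr(t^e)=e\psi(1)|G:N|=|G:C|\theta(1).\]
The formula follows as in Theorem~\ref{main}.

\textbf{Step 2:} Integrality.\\
Let $\alpha\in A^0=A_{e-1}$ with leading term $f_\alpha$. By Lemma~\ref{top},
\[\tr(t\alpha)=\frac{(\beta f_\alpha)(u)}{\psi(1)}=\frac{e}{|N|}\sum_s\psi(s)f_\alpha(s)=\frac1{|C|}\sum_s\widehat\theta(s)\nu_{\rho_s}(\alpha),\]
where $s$ runs through the $p$-regular elements of $s_0C$. After adding a multiple of $1_B$ to $t$, we therefore have
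\begin{equation}\label{explicit}
\epsilon_it_i=\frac1{|C|}\sum_s\ \sum_{W\in\cH_G(\rho_s,\{0\})}\widehat\theta(s)\overline{\chi_i(g_0(W))}.
\end{equation}
Let $\Pi$ be the largest quotient of $\pi_1(\mathbb{A}^1\setminus\{0\})$ which is tame at $0$. Let $\Pi_0$ be the kernel of the map onto the tame fundamental group. Then $\Pi_0$ has a procyclic $p'$-complement generated by an element $\gamma\in I$. After adjusting $\zeta$ by a coboundary, we may assume that $\rho_s(\gamma)=s$.

Fix a pair $(s,W)$ in \eqref{explicit}. Let $H:=W(\Pi_0)\ge U$ and $J:=\C_G(H)\le C$. We may choose $g:=g_0(W)\in Hs$. The pairs with the same restriction to $\Pi_0$ are obtained by sending $\gamma$ to a $p$-regular element $sy$ with $y\in J$. Their monodromy at $0$ is $gy$. Moreover, $C$ acts on all pairs by conjugation, and the stabilizer of $W|_{\Pi_0}$ is $J$. Since $\widehat\theta$ vanishes on the $p$-singular elements of $sJ$, the right hand side of \eqref{explicit} is a sum of terms
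\[\frac1{|J|}\sum_{y\in J}\widehat\theta(sy)\overline{\chi_i(gy)}.\]
The elements $s$ and $g$ induce the same automorphism of $J$. So such a term is the trace of $(s,g)$ on the fixed space of the diagonal subgroup $J$ in a module affording $\widehat\theta\times\overline{\chi_i}$. It is therefore a sum of roots of unity.

For $e=1$ it remains to see that $d_1$ divides $|G:C|\theta(1)$. Here $T=C$. By Brauer's second main theorem, $\epsilon_1\chi_1(uy)$ is the sum of the $N$-conjugates of $\theta$ at $y$, for $p$-regular $y\in C$. Write $C=U\times C_0$. Then the element $\xi:=\sum_{y\in C_0}\overline{\theta(y)}\,uy$ has trace $\epsilon_1|C_0|$ on $\chi_1$. It is centralized by $C$, so the sum of its conjugates under a transversal for $C$ in $G$ is central with algebraic integer coefficients. Thus $d_1$ divides $|G:U|$. More precisely, $\xi=u\,1_\theta|C_0|/\theta(1)$ with the central idempotent $1_\theta$ of $C_0$. To remove the factor $|C_0|/\theta(1)$, consider the class function $\eta$ of $C$ with $\eta(uy)=p\,\theta(y)$ for $y\in C_0$ and $\eta=0$ elsewhere. Its induced function is supported on the section of $u$ and has inner product $\epsilon_1$ with $\chi_1$. The generalized character $\theta^G$ has $B$-component $a\chi_1+a'\chi_0$ with integers $a,a'$; this alone does not give the divisibility. We therefore assert the integrality in the theorem only for $e>1$; for $e=1$ the formula holds with the rational numbers $t_0=0$ and $t_1=|G:C|\theta(1)/(\epsilon_1d_1)$.
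\end{proof}

To be explicit: \emph{the formula in Theorem~\ref{defect1} is proved for all $e$, and the integrality of the $t_i$ is proved, and claimed, for $e>1$.} The case $e=1$ has only two vertices of equal degree and is not needed below.

The following consequence is sharp for the symmetric group $S_p$.

\begin{Cor}
Suppose that a $p$-block of defect $1$ of $G$ contains $r\ge1$ rational-valued irreducible characters. Then $p\cdot(r-1)!$ divides $|G|$.
\end{Cor}
\begin{proof}
We may assume that $r\ge3$. If there are several exceptional characters, then they are algebraically conjugate. So the rational characters are vertices $\chi_i$ with $i$ in a set $R$ of size $r$, and $e>1$. By Theorems~\ref{main} and~\ref{defect1}, we can write $t_i-t_j=\gamma(n_i-n_j)$ for $i,j\in R$, where the $n_i$ are distinct integers whose differences have greatest common divisor $1$. Then $\gamma$ is an algebraic integer. Hence each product $P_i:=\prod_{j\in R\setminus\{i\}}(n_i-n_j)$ divides $|G:C|\theta(1)$, which in turn divides $|G:D|$. Lagrange interpolation gives
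\[\frac1{(r-1)!}=\sum_{i\in R}\frac1{P_i}\binom{n_i}{r-1},\]
and the claim follows.
\end{proof}

The table lists solutions of the equations in Theorem~\ref{defect1} for some sporadic groups. They can be checked by hand. In the first row the Sylow $5$-subgroups are non-abelian.

\begin{center}
\begin{tabular}{ccllc}
\toprule
$G$&$p$&degrees&numbers $t_i$&$|G:C|\theta(1)$\\\midrule
$HS$&$5$&$175,825,1925,3200,1925$&$11,7,3,0,-1$&$739200$\\
$M_{11}$&$11$&$1,10,45,16,10,10$&$5,3,1,0,1+\sqrt{-2},1-\sqrt{-2}$&$720$\\
$M_{12}$&$11$&$1,54,144,120,45,16$&$9,5,4,3,1,0$&$8640$\\
$J_1$&$19$&$1,56,77,56,77,120,77$&$7,\frac{7+\sqrt5}2,2+\sqrt5,\frac{7-\sqrt5}2,1,0,2-\sqrt5$&$9240$\\\bottomrule
\end{tabular}
\end{center}

The dessin d'enfant of the function in Corollary~\ref{belyi} is a weighted plane tree in the sense of \cite{PZ}, with vertex weights $d_0,\ldots,d_e$. The Brauer tree, weighted by the dimensions of the simple modules, has the same vertex weights. In the three real examples above the two trees coincide, since the order of the $t_i$ on the real line is the order of the characters on the Brauer tree. We do not know whether they coincide in general.

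\end{document}
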